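\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{condition}[proposition]{Condition}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Residual Diffusivity for Multiscale Diffusion Processes in Smooth Steady Random Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a diffusion in a smooth, time-independent, incompressible random flow as the molecular diffusivity $\kappa$ tends to zero. The effective diffusivity, which determines the homogenized large deviations action, is expected to stay bounded away from zero in this limit when $d\geq3$. We prove this in every dimension $d\geq4$ for isotropic, mean-zero, $C^\infty$ Gaussian flows whose covariance decays like $|x|^{-\beta}$ with $2<\beta\leq d-1$. No small parameter is needed, and the bound survives the addition of an independent incompressible flow. It follows from a Gaussian lower bound on the Laplace functional that is uniform in time and in $\kappa\in[0,1]$. For faster decay of correlations we obtain power laws. For example, the effective diffusivity of the standard isotropic flow with finite range of dependence is at least $c\kappa^{3/(d-3)}$ when $d\geq7$. The proof controls the medium instead of the noise. The control is a superposition of shear flows along the straight lines that meet the trajectory.
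\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Fix small parameters $\epsilon,\delta>0$ and a number $\kappa\in[0,1]$, and let $X^\epsilon$ be the $\R^d$-valued solution of
\begin{equation}\label{Eq:Main}
dX^\epsilon_t=\frac{\epsilon}{\delta}\,u\Big(\frac{X^\epsilon_t}{\delta},\gamma\Big)dt+\sqrt{2\kappa\epsilon}\,dW_t,\qquad X^\epsilon_0=0.
\end{equation}
Here $W$ is a Wiener process, $\gamma$ is the random medium, and $u(\cdot,\gamma)$ is a smooth, stationary, divergence-free field that does not depend on time. The constant $\kappa$ is the molecular diffusivity. In law, $X^\epsilon_t=\delta Y_{\epsilon t/\delta^2}$, where the fast motion solves
\begin{equation}\label{Eq:Fast}
dY_t=u(Y_t,\gamma)\,dt+\sqrt{2\kappa}\,dW_t,\qquad Y_0=0.
\end{equation}

Equation \eqref{Eq:Main} is the incompressible case of the slow-fast systems whose quenched large deviations are studied by Spiliopoulos \cite{Spil}, for bounded coefficients and $\epsilon/\delta\to\infty$. The action functional given there is that of the homogenized equation. For \eqref{Eq:Main} with $\kappa>0$ it reads
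\begin{equation}\label{Eq:Action}
S(\phi)=\frac14\int_0^T\dot\phi_s\cdot\bar a_\kappa^{-1}\dot\phi_s\,ds,
\end{equation}
where $\bar a_\kappa$ is the effective diffusivity of $Y$. So the cost of every rare event is encoded in $\bar a_\kappa$. This matrix is defined through a corrector, and in general the definition gives only $\kappa I\leq\bar a_\kappa\leq C\kappa^{-1}I$, see \cite{AM}. These bounds leave open whether the large scale fluctuations are produced by the thermal noise or by the flow. One says that the flow has \emph{residual diffusivity} if
\begin{equation}\label{Eq:Residual}
\liminf_{\kappa\downarrow0}\,e\cdot\bar a_\kappa e>0\qquad\text{for every unit vector }e.
\end{equation}
In that case the action \eqref{Eq:Action} stays bounded as the molecular noise is switched off. The aim of this paper is to prove \eqref{Eq:Residual} for smooth steady random flows.

Property \eqref{Eq:Residual} is the premise of the notion of eddy diffusivity, which goes back to Taylor \cite{Taylor}. Kraichnan \cite{Kraichnan} simulated tracers in frozen isotropic Gaussian flows and observed diffusion in dimension three, while in dimension two he saw trapping. See \cite{BCVV,Isichenko,MK} for the later physical literature. Steady planar flows do behave differently: $\bar a_\kappa$ is of order $\kappa^{1/2}$ for cellular flows \cite{FP,Koralov}, and the order $\kappa^{3/13}$ is predicted for random ones \cite{Isichenko}.

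The rigorous results in the direction of \eqref{Eq:Residual} that we know rely on an additional mechanism. In \cite{CX,FK99,FK02} the field is a Markov process in time, so that the medium supplies fresh noise. In \cite{KP} the field is a small perturbation of a constant flow, and a weak coupling limit is taken. In \cite{AV,ABK,FM}, estimates independent of $\kappa$ are proved for rough fields, which have eddies at all small scales. Iyer and Nolen \cite{IN} and Cooperman, Iyer and Nolen \cite{CIN} prove residual diffusivity for noisy Bernoulli maps, and describe the continuous time statement as a conjecture. The resolvent lower bounds of \cite{KO,TV} for steady flows are proved at fixed $\kappa>0$ and use the molecular dissipation.

A smooth steady flow with mean zero has none of these features. The tracer may return to its past arbitrarily often, and invariant tori may trap it for a time that diverges as $\kappa\downarrow0$. Our results are as follows.
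\begin{itemize}
\item Suppose that the flow has an independent Gaussian component of amplitude $\sigma$, with covariance decaying like $|x|^{-\beta}$ for some $\beta\leq d-1$. Then the Laplace functional of $Y_t$ dominates that of a Brownian motion with diffusivity $c\sigma^2/U$, where $U=1+\E|u(0)|$. This holds for all $t\geq1$ and all $\kappa\in[0,1]$, including $\kappa=0$ (Theorem \ref{T:Laplace}).
\item Consequently \eqref{Eq:Residual} holds, with $\bar a_\kappa$ finite, for smooth isotropic Gaussian flows with $d\geq4$ and $2<\beta\leq d-1$ (Theorem \ref{T:Residual}). To our knowledge this is the first published setting of steady $C^\infty$ random flows with mean zero in which \eqref{Eq:Residual} is proved.
\item For faster decay we get $\bar a_\kappa\geq c\kappa^\theta I$ with an explicit $\theta$. For finite range of dependence, $\theta=3/(d-3)$ (Theorem \ref{T:Power}).
\end{itemize}
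We do not settle the whole problem. In dimension three Theorem \ref{T:Laplace} applies only for $\beta\leq2$, where a finite effective diffusivity is not expected. For finite range of dependence we obtain a power law, and not \eqref{Eq:Residual} itself. Section \ref{S:Threshold} explains where the restriction comes from.

As in \cite{Spil}, the argument starts from a control problem. The representation of Bou\'e and Dupuis \cite{BD} controls the Wiener process, and a drift $\eta$ then costs $|\eta|^2/4\kappa$ per unit time. We control the medium instead. By incompressibility, adding a constant $\eta$ to $u$ changes the mean displacement by exactly $t\eta$. To reproduce this change it suffices to add $\eta$ near the trajectory. The perturbation must be divergence free, however, and the trajectory may fold into a surface that blocks the return flux. The main point is to carry the flux to infinity along the straight lines that meet the trajectory. The cost is then the measure of this set of lines. It is bounded by the number of cells visited, whatever the shape of the trajectory, so no information about the dynamics is needed.

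Several ingredients are known. The identity for the mean displacement is classical \cite{PS,Zirbel}. Bounding fluctuations from below by a response divided by an entropy is an idea found in \cite{WA} for disordered systems and in \cite{DS} for currents. That one pays entropy only for the part of a random medium that is actually explored was exploited in percolation by Dewan and Muirhead \cite{DM} and by Hutchcroft \cite{Hutchcroft}. Our estimate of the cost uses the Fourier slice identity for the X-ray transform \cite{Natterer}. No result of \cite{Spil} is used in the proofs.

Section \ref{S:Setup} contains the assumptions and the known facts that we need, and Section \ref{S:Main} the main results. In Section \ref{S:Control} we prove the variational inequality. In Section \ref{S:ProofLaplace} we construct the control and prove Theorems \ref{T:Laplace} and \ref{T:Residual}. Theorem \ref{T:Power} is proved in Section \ref{S:ProofPower}, and Section \ref{S:Threshold} discusses the threshold $\beta=d-1$. Two standard lemmas are proved in Appendix \ref{S:Appendix}.

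\section{Assumptions, notation and known results}\label{S:Setup}

Throughout, $d\geq2$. The medium is a probability space $(\Gamma,\mathcal G,\nu)$ with a measurable group $\{\tau_y\}_{y\in\R^d}$ of measure preserving maps. A field is stationary if it has the form $\tilde u(\tau_y\gamma)$. The Wiener process $W$ is independent of the medium. The symbols $\E$ and $\Var$ refer to the joint law, and $\E_W$ integrates over $W$ only. We write
\[
\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx,\qquad \Pi(k)=I-\frac{k\otimes k}{|k|^2}.
\]

\begin{condition}\label{A:Flow}
We have $u=u_0+u_1$, where $u_0$ and $u_1$ are independent stationary fields with the following properties.
\begin{enumerate}
\item The field $u_0$ is smooth and divergence free, and $\E\exp\big(a\sup_{|y|\leq1}|u_0(y)|\big)<\infty$ for some $a>0$.
\item The field $u_1$ is centered and Gaussian, with
\begin{equation}\label{Eq:Covariance}
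\E\big[u_1(x)\otimes u_1(y)\big]=\sigma^2\int_{\R^d}e^{ik\cdot(x-y)}\,|k|^{\beta-d}\,|\hat\varphi(k)|^2\,\Pi(k)\,dk.
\end{equation}
Here $\sigma,\beta>0$, and $\varphi$ is a real Schwartz function with $\int\varphi=1$.
\end{enumerate}
\end{condition}

The field $u_1$ is smooth and divergence free, and it satisfies the moment bound in (1). By the Borel--Cantelli lemma, $|u(y)|$ grows at most logarithmically. Hence \eqref{Eq:Fast} has a unique global solution for every continuous driving path.

\begin{example}\label{Ex:Flows}
(a) If $u_0=0$ and $\varphi$ is radial, then $u$ is the usual isotropic Gaussian flow with a power law spectrum and an ultraviolet cutoff. For $\beta<d$ its covariance decays like $|x|^{-\beta}$.

(b) Let $\varphi$ be radial with compact support. Let $H$ be the skew matrix whose entries above the diagonal are convolutions of $\varphi$ with independent white noises. Then $u_1=\nabla\cdot H$ satisfies \eqref{Eq:Covariance} with $\beta=d+2$. This is the standard isotropic flow with finite range of dependence.

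(c) Let $u$ be any smooth, centered, divergence-free stationary Gaussian field whose spectral measure dominates the one in \eqref{Eq:Covariance}. Then $u$ has the law of a field satisfying Condition \ref{A:Flow}. Since $\hat\varphi$ may have compact support, it suffices that the spectral density be at least $c|k|^{\beta-d}\Pi(k)$ near $k=0$.

(d) The field $u_0$ may be any smooth periodic incompressible flow with a uniform random shift.
\end{example}

For $\eta\in\R^d$, let $Y^\eta$ solve \eqref{Eq:Fast} with $u+\eta$ in place of $u$. The next two lemmas are classical, see \cite{PS,Zirbel} for the first and \cite{Nash,CL} for the second. We include proofs in Appendix \ref{S:Appendix}.

\begin{lemma}\label{L:Stationary}
For all $\kappa\geq0$, $\eta\in\R^d$, $s\geq0$ and measurable $f:\Gamma\to[0,\infty]$,
\[
\E\big[f(\tau_{Y^\eta_s}\gamma)\,\big|\,W\big]=\int f\,d\nu.
\]
\end{lemma}

In particular,
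\begin{equation}\label{Eq:Response}
\E Y^\eta_t=t\,\big(\E u(0)+\eta\big)=\E Y_t+t\eta.
\end{equation}
By Jensen's inequality in time, the lemma also shows that $|Y_t|$ has a finite exponential moment of some positive order for each $t$.

\begin{lemma}\label{L:Nash}
Let $\kappa>0$, and let $V$ be a smooth divergence-free field of at most linear growth. For every starting point and every $s>0$, the solution of $dy=V(y)\,ds+\sqrt{2\kappa}\,dW$ has at time $s$ a density bounded by $C_d(\kappa s)^{-d/2}$.
\end{lemma}

The following condition is needed only to define $\bar a_\kappa$.

\begin{condition}\label{A:Stream}
The medium is ergodic, and $u=\nabla\cdot H$ for a stationary skew matrix field $H$ with $\E|H(0)|^2<\infty$.
\end{condition}

For $u_0=0$, this holds exactly when $\beta>2$. Given $\kappa,\rho>0$ and a unit vector $e$, let $\chi_\rho$ be the stationary solution of the resolvent equation
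\[
\rho\chi_\rho-\kappa\Delta\chi_\rho-u\cdot\nabla\chi_\rho=e\cdot u.
\]

\begin{proposition}[\cite{Oelschlager} and {\cite[Chapter 11]{KLO}}]\label{P:Homogenization}
Assume Conditions \ref{A:Flow} and \ref{A:Stream}, and let $\kappa>0$. As $\rho\downarrow0$, we have $\rho\,\E\chi_\rho(0)^2\to0$, and $\nabla\chi_\rho(0)$ converges in $L^2(\nu)$ to a limit $\xi_e$. The law of $Y_t/\sqrt t$ converges to the centered Gaussian law with covariance $2\bar a_\kappa$, where
\begin{equation}\label{Eq:Abar}
e\cdot\bar a_\kappa e=\kappa\,\E|e+\xi_e|^2<\infty.
\end{equation}
\end{proposition}

If $H$ has all moments, as in the Gaussian case, the invariance principle holds with the same matrix for almost every medium \cite{FK97}. It\^o's formula gives
\[
e\cdot Y_t=\chi_\rho(0)-\chi_\rho(Y_t)+\rho\int_0^t\chi_\rho(Y_s)\,ds+\sqrt{2\kappa}\int_0^t\big(e+\nabla\chi_\rho(Y_s)\big)\cdot dW_s.
\]
Take $\rho=1/t$. By Lemma \ref{L:Stationary} and Proposition \ref{P:Homogenization}, the first three terms are $o(\sqrt t)$ in $L^2$. Therefore
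\begin{equation}\label{Eq:VarianceLimit}
e\cdot\bar a_\kappa e=\lim_{t\to\infty}\frac{\Var(e\cdot Y_t)}{2t}.
\end{equation}

Finally we recall the Cameron--Martin space $\cH$ of $u_1$, see \cite{Janson}. It consists of the functions $h(x)=\E[Z\,u_1(x)]$, where $Z$ belongs to the closed linear span in $L^2$ of the coordinates of the vectors $u_1(x)$. The norm is $\|h\|^2=\E Z^2$. By the Riesz representation theorem, a function $h$ belongs to $\cH$ and has $\|h\|\leq L$ as soon as
\begin{equation}\label{Eq:Riesz}
\Big|\sum_ja_j\cdot h(x_j)\Big|^2\leq L^2\,\Var\Big(\sum_ja_j\cdot u_1(x_j)\Big)
\end{equation}
for all finite families of points $x_j$ and vectors $a_j$. For $\lambda\in\R$ and measurable $\Phi\geq0$, the Cameron--Martin formula reads
\begin{equation}\label{Eq:CM}
\E\,\Phi(u_1+\lambda h)=\E\Big[\Phi(u_1)\exp\Big(\lambda Z-\frac{\lambda^2}{2}\|h\|^2\Big)\Big].
\end{equation}

\section{Main results}\label{S:Main}

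The first result is a bound that does not involve the molecular diffusivity. It needs neither ergodicity nor a stream matrix. Set
\[
U=1+\E|u(0)|.
\]

\begin{theorem}\label{T:Laplace}
Assume Condition \ref{A:Flow}, with $0<\beta\leq d-1$ and $\varphi$ of compact support. There is $c>0$, depending only on $d$, $\beta$ and $\varphi$, such that for all $\kappa\in[0,1]$, $t\geq1$ and $|p|\leq1$,
\begin{equation}\label{Eq:Laplace}
\log\E\exp\big(p\cdot(Y_t-\E Y_t)\big)\geq\frac{c\,\sigma^2}{U}\,|p|^2\,t.
\end{equation}
Moreover, for every unit vector $e$,
\begin{equation}\label{Eq:Variance}
\Var(e\cdot Y_t)\geq\frac{2c\,\sigma^2}{U}\,t.
\end{equation}
\end{theorem}

The field $u_0$ enters only through the mean speed. The quantity $\sigma^2/U$ is the order that Taylor's formula predicts for a tracer swept through $u_1$ along a straight line at speed $U$. So an independent incompressible flow cannot push the dispersion below this order, however it folds or traps the trajectories.

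In the variables of \eqref{Eq:Main}, inequality \eqref{Eq:Laplace} becomes
\[
\epsilon\log\E\exp\Big(\frac{p\cdot(X^\epsilon_T-\E X^\epsilon_T)}{\epsilon}\Big)\geq\frac{c\,\sigma^2}{U}\,|p|^2\,T,
\qquad |p|\leq\frac{\epsilon}{\delta},\quad T\geq\frac{\delta^2}{\epsilon}.
\]
This is a bound on the averaged Laplace functional at every separation of scales, and $\kappa$ may depend on $\epsilon$ in any way.

\begin{theorem}\label{T:Residual}
Let $d\geq4$ and $2<\beta\leq d-1$. Assume Conditions \ref{A:Flow} and \ref{A:Stream}, with $\varphi$ of compact support. Then $\bar a_\kappa$ is finite for every $\kappa\in(0,1]$, and
\[
\bar a_\kappa\geq\frac{c\,\sigma^2}{U}\,I,
\]
with the constant $c$ of Theorem \ref{T:Laplace}. In particular, for these $d$, $\beta$ and $\varphi$, the smooth, steady, isotropic, mean-zero flows of Example \ref{Ex:Flows}(a) have residual diffusivity.
\end{theorem}

Hence the action \eqref{Eq:Action} is at most $U(4c\sigma^2)^{-1}\int_0^T|\dot\phi_s|^2ds$ for all $\kappa\in(0,1]$. By \eqref{Eq:Abar}, the theorem also says that a passive scalar with an imposed mean gradient is dissipated at a rate that does not vanish with $\kappa$, although the velocity is smooth.

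The last result covers faster decay of correlations and arbitrary ultraviolet cutoffs.

\begin{theorem}\label{T:Power}
Let $d\geq4$, and assume Condition \ref{A:Flow} with $0<\beta<2d-4$. Set
\[
\theta=\frac{\max\{\beta-d+1,\,0\}}{d-3}\in[0,1).
\]
For every $\theta'>\theta$ there is $c>0$, depending on $\theta'$ and on the laws of $u_0$ and $u_1$, such that for all $\kappa\in(0,1]$, $t\geq1$ and $|p|\leq1$,
\[
\log\E\exp\big(p\cdot(Y_t-\E Y_t)\big)\geq c\,\kappa^{\theta'}|p|^2\,t.
\]
If Condition \ref{A:Stream} also holds, then $\bar a_\kappa\geq c\,\kappa^{\theta'}I$. If $\varphi$ has compact support, one may take $\theta'=\theta$.
\end{theorem}

For the finite range flow of Example \ref{Ex:Flows}(b) in dimension $d\geq7$, this gives
\[
\bar a_\kappa\geq c\,\kappa^{3/(d-3)}I.
\]
By Example \ref{Ex:Flows}(c), the same holds with an arbitrarily small loss in the exponent for analytic flows, such as the one with spectral density $|k|^2e^{-|k|^2}\Pi(k)$. The exponent tends to the conjectured value $0$ as $d\to\infty$.

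\section{A variational inequality with the control acting on the medium}\label{S:Control}

Fix $t>0$ and $\eta\in\R^d$. For $z\in\Z^d$ let $Q_z=z+[0,1)^d$, and for a finite nonempty set $A\subset\Z^d$ let $K_A=\bigcup_{z\in A}Q_z$. For a continuous path $y$ on $[0,t]$, let $\cA(y)$ be the finite set of $z$ such that $y$ visits $Q_z$. We abbreviate $\cA^\eta=\cA(Y^\eta)$.

\begin{proposition}\label{P:Variational}
Assume Condition \ref{A:Flow}, and let $D\geq0$, with $D=0$ if $\kappa=0$. Suppose that for every finite nonempty $A\subset\Z^d$ we are given a deterministic, bounded, smooth $h_A\in\cH$ with
\[
|h_A-\eta|\leq D\quad\text{on }K_A.
\]
Then, for every $p\in\R^d$,
\begin{equation}\label{Eq:Variational}
\log\E\exp\big(p\cdot(Y_t-\E Y_t)\big)\geq t\,p\cdot\eta-\frac12\,\E\|h_{\cA^\eta}\|^2-\frac{tD^2}{4\kappa}.
\end{equation}
The last term is read as zero when $D=0$.
\end{proposition}

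\begin{proof}
We may assume that $\E\|h_{\cA^\eta}\|^2<\infty$. For a smooth field $V$ of at most linear growth, let $Y[V]$ be the solution on $[0,t]$ of \eqref{Eq:Fast} with drift $V$. Thus $Y^\eta=Y[u+\eta]$. Let $Z_A$ be the Gaussian variable associated with $h_A$. If $\kappa>0$, set
\[
N_A=\frac1{\sqrt{2\kappa}}\int_0^t(\eta-h_A)(Y^\eta_s)\cdot dW_s,\qquad
J_A=\frac1{2\kappa}\int_0^t|\eta-h_A|^2(Y^\eta_s)\,ds.
\]
If $\kappa=0$, set $N_A=J_A=0$. Define
\[
M=\sum_A1_{\{\cA^\eta=A\}}\,(Z_A+N_A),\qquad
J=\sum_A1_{\{\cA^\eta=A\}}\,\big(\|h_A\|^2+J_A\big).
\]
On the event $\{\cA^\eta=A\}$ the path stays in $K_A$. Hence
\begin{equation}\label{Eq:MeanCost}
\E J\leq\E\|h_{\cA^\eta}\|^2+\frac{tD^2}{2\kappa}<\infty.
\end{equation}

\emph{Step 1: a change of measure.} We claim that for every $\lambda\in\R$ and every measurable functional $F\geq0$ of the path,
\begin{equation}\label{Eq:Density}
\E\,F\big(Y[u+(1+\lambda)\eta]\big)=\E\Big[F(Y^\eta)\exp\Big(\lambda M-\frac{\lambda^2}2J\Big)\Big].
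\end{equation}
Fix $A$, and put
\[
F_A(y)=F(y)\,1_{\{\cA(y)=A\}},\qquad
\Phi(V)=\E_W\,F_A\big(Y[V+\lambda(\eta-h_A)]\big).
\]
For almost every medium,
\begin{equation}\label{Eq:Girsanov}
\E_W\Big[F_A(Y^\eta)\exp\Big(\lambda N_A-\frac{\lambda^2}2J_A\Big)\Big]=\Phi(u+\eta).
\end{equation}
For $\kappa>0$ this is Girsanov's theorem, which applies because $\eta-h_A$ is bounded. For $\kappa=0$, the drifts $u+\eta$ and $u+\eta+\lambda(\eta-h_A)$ agree on $K_A$. If either of the two solutions has $A$ as its set of visited cells, then it stays in $K_A$ and also solves the other equation. By uniqueness the two solutions then coincide. So $F_A$ takes the same value on both, which is \eqref{Eq:Girsanov}.

Multiply \eqref{Eq:Girsanov} by $\exp(\lambda Z_A-\frac{\lambda^2}2\|h_A\|^2)$ and average over the medium. Since $u_0$ is independent of $u_1$, formula \eqref{Eq:CM} turns the right side into
\[
\E\,\Phi(u+\eta+\lambda h_A)=\E\,F_A\big(Y[u+(1+\lambda)\eta]\big).
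\]
Summing over the countably many sets $A$ gives \eqref{Eq:Density}.

\emph{Step 2: $M$ is centered.} With $F=1$, \eqref{Eq:Density} says that
\[
\E\exp\Big(\lambda M-\frac{\lambda^2}2J\Big)=1\qquad\text{for all }\lambda\in\R.
\]
The cases $\lambda=\pm1$ and \eqref{Eq:MeanCost} show that $M$ is integrable. Jensen's inequality then gives $\lambda\,\E M\leq\frac{\lambda^2}2\E J$ for all real $\lambda$. Hence $\E M=0$.

\emph{Step 3: conclusion.} Take $\lambda=-1$ and $F(y)=e^{p\cdot y_t}$ in \eqref{Eq:Density}. By Jensen's inequality,
\[
\log\E\,e^{p\cdot Y_t}=\log\E\exp\Big(p\cdot Y^\eta_t-M-\frac12J\Big)\geq p\cdot\E Y^\eta_t-\frac12\E J.
\]
Now \eqref{Eq:Variational} follows from \eqref{Eq:Response} and \eqref{Eq:MeanCost}.
\end{proof}

Note that $h_{\cA^\eta}$ depends on the whole trajectory. This causes no difficulty, because each change of measure is made with $A$ fixed.

\section{Proof of Theorems \ref{T:Laplace} and \ref{T:Residual}}\label{S:ProofLaplace}

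In this section, constants denoted by $C$ depend only on $d$, $\beta$ and $\varphi$.

\subsection{Construction of the control}

Let $d\omega$ be the uniform probability measure on the unit sphere $S^{d-1}$, and let $\pi_\omega$ be the orthogonal projection onto $\omega^\perp$. Fix a smooth radial probability density $\zeta$ on $\R^{d-1}$, supported in the unit ball. Being radial, it can be regarded as a function on each hyperplane $\omega^\perp$.

Let $\ell\geq1$ and $r=\ell+\sqrt d+1$. For a finite nonempty $A\subset\Z^d$, define the shadow of $A$ in the direction $\omega$, and its smoothed indicator, by
\[
E_\omega=\bigcup_{z\in A}\big\{y\in\omega^\perp:|y-\pi_\omega z|\leq r\big\},\qquad
\psi_\omega=\zeta*1_{E_\omega}.
\]
Then $0\leq\psi_\omega\leq1$, and
\begin{equation}\label{Eq:PsiOne}
\psi_\omega(\pi_\omega x)=1\qquad\text{whenever }\operatorname{dist}(x,K_A)\leq\ell.
\end{equation}
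Write $\hat\psi_\omega$ for the Fourier transform on $\omega^\perp$, and set
\[
\cE_\ell(A)=\int_{S^{d-1}}\int_{\omega^\perp}|k|^{d-1-\beta}\,|\hat\psi_\omega(k)|^2\,dk\,d\omega.
\]
This is finite when $\beta<2d-2$.

\begin{lemma}\label{L:Control}
Let $0<\beta<2d-2$, $\ell\geq1$ and $\eta\in\R^d$. For every finite nonempty $A\subset\Z^d$ there is a bounded smooth $h_A\in\cH$ such that
\begin{align}
|h_A-\eta|&\leq(d+1)\,|\eta|\int_{|y|>\ell}|\varphi(y)|\,dy\qquad\text{on }K_A,\label{Eq:Error}\\
\|h_A\|^2&\leq C\sigma^{-2}|\eta|^2\,\cE_\ell(A).\label{Eq:Norm}
\end{align}
\end{lemma}

\begin{proof}
Set
\[
g(x)=d\int_{S^{d-1}}(\omega\cdot\eta)\,\omega\,\psi_\omega(\pi_\omega x)\,d\omega,\qquad h_A=\varphi*g.
\]
For each $\omega$, the integrand is a shear flow along the lines of direction $\omega$ that pass near $K_A$. We have $|g|\leq d|\eta|$, so $h_A$ is bounded and smooth. Since $d\int\omega\otimes\omega\,d\omega=I$, property \eqref{Eq:PsiOne} gives $g=\eta$ within distance $\ell$ of $K_A$. Together with $h_A-\eta=\varphi*(g-\eta)$, this proves \eqref{Eq:Error}.

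To prove \eqref{Eq:Norm} we verify \eqref{Eq:Riesz}. Given points $x_j$ and vectors $a_j$, let $v(y)=\sum_ja_j\varphi(x_j-y)$. This is a Schwartz vector field. By the definition of $h_A$ and by \eqref{Eq:Covariance},
\begin{equation}\label{Eq:Pairing}
\sum_ja_j\cdot h_A(x_j)=\int g\cdot v,\qquad
\Var\Big(\sum_ja_j\cdot u_1(x_j)\Big)=\sigma^2\int_{\R^d}|k|^{\beta-d}\,|\Pi(k)\hat v(k)|^2\,dk.
\end{equation}
The function $y\mapsto\int_\R v(y+s\omega)\,ds$ on $\omega^\perp$ has as Fourier transform the restriction of $\hat v$ to $\omega^\perp$. Fubini's theorem and Plancherel's theorem on $\omega^\perp$ therefore give
\[
\int g\cdot v=\frac{d}{(2\pi)^{d-1}}\int_{S^{d-1}}(\omega\cdot\eta)\int_{\omega^\perp}\overline{\hat\psi_\omega(k)}\;\omega\cdot\hat v(k)\,dk\,d\omega.
\]
For $k\in\omega^\perp$ we have $\omega\cdot\hat v(k)=\omega\cdot\Pi(k)\hat v(k)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Eq:CS}
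\Big|\int g\cdot v\Big|^2\leq C|\eta|^2\,\cE_\ell(A)\int_{S^{d-1}}\int_{\omega^\perp}|k|^{\beta-d+1}\,|\Pi(k)\hat v(k)|^2\,dk\,d\omega.
\end{equation}
For every measurable $G\geq0$,
\[
\int_{S^{d-1}}\int_{\omega^\perp}G(k)\,dk\,d\omega=c_d\int_{\R^d}G(k)\,\frac{dk}{|k|}.
\]
Indeed, both sides are integrals against rotation invariant measures whose radial parts are multiples of $s^{d-2}ds$. So the double integral in \eqref{Eq:CS} equals $c_d\sigma^{-2}$ times the variance in \eqref{Eq:Pairing}. This is \eqref{Eq:Riesz} with $L^2=C\sigma^{-2}|\eta|^2\cE_\ell(A)$.
\end{proof}

When $\beta\leq d-1$, the cost is bounded by the number $|A|$ of cells, however they are arranged.

\begin{lemma}\label{L:Linear}
If $0<\beta\leq d-1$, then $\cE_\ell(A)\leq C\ell^{d-1}|A|$.
\end{lemma}

\begin{proof}
The function $|k|^{d-1-\beta}|\hat\zeta(k)|^2$ is bounded. By Plancherel's theorem, the inner integral in the definition of $\cE_\ell(A)$ is at most $C$ times the area of $E_\omega$. This area is at most $Cr^{d-1}|A|$.
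\end{proof}

\subsection{The number of visited cells}

For $t\geq1$, we divide $[0,t]$ into $n=\lceil t\rceil\leq2t$ intervals $[s_j,s_{j+1}]$ of equal length. This length lies in $[\frac12,1]$.

\begin{lemma}\label{L:Range}
For $\kappa\in[0,1]$, $t\geq1$ and $\eta\in\R^d$, we have $\E|\cA^\eta|\leq C_d\,(U+|\eta|)\,t$.
\end{lemma}

\begin{proof}
Let
\begin{equation}\label{Eq:LB}
L_j=\int_{s_j}^{s_{j+1}}|u(Y^\eta_s)+\eta|\,ds,\qquad
B_j=\sqrt2\sup_{s_j\leq s\leq s_{j+1}}|W_s-W_{s_j}|.
\end{equation}
During the $j$th interval, $Y^\eta$ stays within distance $B_j$ of a curve of length $L_j$. It therefore visits at most $C_d(1+L_j)(1+B_j)^d$ cells. By Lemma \ref{L:Stationary}, $\E[1+L_j\mid W]\leq U+|\eta|$. Also $\E(1+B_j)^d\leq C_d$. Summing over $j$ gives the claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T:Laplace}]
Choose $\ell\geq1$ so that $\varphi$ is supported in the ball of radius $\ell$. By \eqref{Eq:Error}, Proposition \ref{P:Variational} applies with $D=0$. Lemmas \ref{L:Control}, \ref{L:Linear} and \ref{L:Range} give a constant $C_1=C_1(d,\beta,\varphi)$ such that, for $|\eta|\leq U$,
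\begin{equation}\label{Eq:Quadratic}
\log\E\exp\big(p\cdot(Y_t-\E Y_t)\big)\geq t\,p\cdot\eta-\frac{C_1U}{2\sigma^2}\,|\eta|^2\,t.
\end{equation}
Since $u_1$ is symmetric and independent of $u_0$, we have $\E|u_1(0)|\leq\E|u(0)|$. Hence $\sigma\leq C_0U$, with $C_0=C_0(d,\beta,\varphi)$. Enlarge $C_1$ so that $C_1\geq C_0^2$. Then for $|p|\leq1$ the vector
\[
\eta=\frac{\sigma^2}{C_1U}\,p
\]
satisfies $|\eta|\leq U$. With this choice, \eqref{Eq:Quadratic} is \eqref{Eq:Laplace} with $c=1/(2C_1)$.

For fixed $t$, the variable $|Y_t|$ has a finite exponential moment. So for $p=\lambda e$ the left side of \eqref{Eq:Laplace} equals $\frac12\lambda^2\Var(e\cdot Y_t)+o(\lambda^2)$ as $\lambda\to0$. This gives \eqref{Eq:Variance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Residual}]
The matrix $\bar a_\kappa$ is finite by Proposition \ref{P:Homogenization}. The lower bound follows from \eqref{Eq:Variance} and \eqref{Eq:VarianceLimit}. If $u_0=0$, the medium is ergodic because its spectral measure has a density. It has a square integrable stream matrix because $|k|^{\beta-d-2}$ is integrable near the origin for $\beta>2$. So Condition \ref{A:Stream} holds for the flows of Example \ref{Ex:Flows}(a).
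\end{proof}

\section{Proof of Theorem \ref{T:Power}}\label{S:ProofPower}

For $\beta>d-1$ the cost depends on the shape of the visited set. We bound it by an energy, and then use the molecular noise to show that this set is sparse at large scales. In this section, constants may depend on the laws of $u_0$ and $u_1$. They do not depend on $\kappa$, $t$, $\eta$, $\ell$, $R$ or $A$.

In the next two lemmas we assume $d-1<\beta<2d-4$ and write
\[
\alpha=\beta-d+1\in(0,d-3),\qquad m=d-1-\alpha\in(2,d-1).
\]

\begin{lemma}\label{L:Energy}
For all $\ell,R\geq1$ and all finite nonempty $A\subset\Z^d$,
\[
\cE_\ell(A)\leq C\ell^{3d}\Big(R^\alpha|A|+\sum_{z,z'\in A}(R+|z-z'|)^{-m}\Big).
\]
\end{lemma}

\begin{proof}
We have $|\hat\psi_\omega|\leq|\widehat{1_{E_\omega}}|$. Since $0<\alpha<d-1$, the formula for the Riesz energy in $\R^{d-1}$ gives
\[
\int_{\omega^\perp}|k|^{-\alpha}|\hat\psi_\omega(k)|^2\,dk\leq C\iint_{E_\omega\times E_\omega}|y-y'|^{-m}\,dy\,dy'.
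\]
The pairs with $|y-y'|\leq R$ contribute at most $CR^\alpha r^{d-1}|A|$.

For the other pairs, $|y-y'|^{-m}\leq2^m(R+|y-y'|)^{-m}$. If $y$ and $y'$ are within distance $r$ of $\pi_\omega z$ and $\pi_\omega z'$ respectively, then
\[
R+|\pi_\omega(z-z')|\leq(1+2r)(R+|y-y'|).
\]
So these pairs contribute at most
\[
Cr^{2(d-1)+m}\sum_{z,z'\in A}\big(R+|\pi_\omega(z-z')|\big)^{-m}.
\]
It remains to average over $\omega$. For $x\neq0$, let $\vartheta$ be the angle between $x$ and $\omega$. Then
\[
R+|\pi_\omega x|=R+|x|\sin\vartheta\geq(R+|x|)\sin\vartheta.
\]
The average of $(\sin\vartheta)^{-m}$ is a multiple of $\int_0^\pi(\sin\vartheta)^{d-2-m}d\vartheta$, which is finite because $m<d-1$. Since $r\leq C\ell$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:Pairs}
For $\kappa\in(0,1]$, $|\eta|\leq1$, $t\geq1$ and $R\geq1$,
\[
\E\sum_{z,z'\in\cA^\eta}(R+|z-z'|)^{-m}\leq C\kappa^{-1}R^{2-m}\,t.
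\]
\end{lemma}

\begin{proof}
Put $y_j=Y^\eta_{s_j}$ and $G_j=1+L_j+B_j$, with $L_j$ and $B_j$ as in \eqref{Eq:LB}. By Lemma \ref{L:Stationary} and Minkowski's inequality, every moment of $G_j$ is bounded uniformly in $j$, $t$, $\kappa$ and $\eta$.

The cells visited during the $j$th interval lie within distance $CG_j$ of $y_j$, and there are at most $CG_j^d$ of them. If $Q_z$ is visited during the $i$th interval and $Q_{z'}$ during the $j$th, then
\[
R+|y_i-y_j|\leq C(G_i+G_j)(R+|z-z'|).
\]
Consequently,
\begin{equation}\label{Eq:PairSum}
\sum_{z,z'\in\cA^\eta}(R+|z-z'|)^{-m}\leq C\sum_{i,j=0}^{n-1}(G_i+G_j)^{3d}\,(R+|y_i-y_j|)^{-m}.
\end{equation}

Choose $q>1$ with $mq<d$. Let $i<j$ and $b=\sqrt{\kappa(s_j-s_i)}$. Given the medium and the path up to time $s_i$, the increment $y_j-y_i$ has a density bounded by $Cb^{-d}$, by Lemma \ref{L:Nash}. Splitting according to whether $|y_j-y_i|\leq b$, we get $\E|y_j-y_i|^{-mq}\leq Cb^{-mq}$. We combine this with the trivial bound $R^{-mq}$ and with $s_j-s_i\geq(j-i)/2$. The result is
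\[
\Big(\E\,(R+|y_i-y_j|)^{-mq}\Big)^{1/q}\leq C\big(R+\sqrt{\kappa|i-j|}\big)^{-m},
\]
and this also holds for $i=j$. By H\"older's inequality, the expectation of \eqref{Eq:PairSum} is at most
\[
Cn\sum_{j\geq0}\big(R+\sqrt{\kappa j}\big)^{-m}\leq Cn\Big(R^{-m}+\int_0^\infty\big(R+\sqrt{\kappa s}\big)^{-m}ds\Big)\leq C\kappa^{-1}R^{2-m}\,t.
\]
In the last step we used $m>2$ and $\kappa\leq1\leq R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Power}]
Let $|\eta|\leq1$. We first show that
\begin{equation}\label{Eq:MeanEnergy}
\E\,\cE_\ell(\cA^\eta)\leq C\ell^{3d}\kappa^{-\theta}\,t.
\end{equation}
If $\beta\leq d-1$, then $\theta=0$ and this follows from Lemmas \ref{L:Linear} and \ref{L:Range}. If $\beta>d-1$, take $R=\kappa^{-1/(d-3)}$. Then
\[
R^\alpha=\kappa^{-1}R^{2-m}=\kappa^{-\theta},
\]
and \eqref{Eq:MeanEnergy} follows from Lemmas \ref{L:Energy}, \ref{L:Pairs} and \ref{L:Range}.

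Suppose that $\varphi$ has compact support and $\theta'=\theta$. We fix $\ell$ as in the proof of Theorem \ref{T:Laplace}, so that $D=0$.

For general $\varphi$ and $\theta'>\theta$, we take $\ell=\kappa^{-(\theta'-\theta)/(3d)}$. As $\varphi$ is a Schwartz function, the right side of \eqref{Eq:Error} is at most $C_N|\eta|\ell^{-N}$ for every $N$. With $N$ large, we may therefore take $D=C|\eta|\sqrt\kappa$.

In both cases Proposition \ref{P:Variational}, together with \eqref{Eq:Norm} and \eqref{Eq:MeanEnergy}, gives a constant $C_2\geq1$ such that
\[
\log\E\exp\big(p\cdot(Y_t-\E Y_t)\big)\geq t\,p\cdot\eta-\frac{C_2}2\,\kappa^{-\theta'}|\eta|^2\,t.
\]
The choice $\eta=\kappa^{\theta'}p/C_2$ is admissible for $|p|\leq1$, and it proves the first assertion. Letting $p\to0$ as before, we obtain $\Var(e\cdot Y_t)\geq2c\kappa^{\theta'}t$. Under Condition \ref{A:Stream}, the bound on $\bar a_\kappa$ then follows from \eqref{Eq:VarianceLimit}.
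\end{proof}

\section{The threshold $\beta=d-1$}\label{S:Threshold}

In the plane, the range of $\beta$ in Theorem \ref{T:Laplace} cannot be enlarged.

\begin{proposition}
Let $d=2$, $\beta>1$, $\kappa=0$ and $u_0=e_1$. Then $\Var(e_2\cdot Y_t)=o(t)$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Write $u_1=(\partial_2\Psi,-\partial_1\Psi)$ with $\Psi(0)=0$. The function $y_2+\Psi(y)$ is constant along the flow, so $e_2\cdot Y_t=-\Psi(Y_t)$. Fix $\beta'$ with $1<\beta'<\min\{\beta,2\}$. By \eqref{Eq:Covariance},
\[
\E|\Psi(x)-\Psi(y)|^2\leq C\int_{\R^2}\big|e^{ik\cdot(x-y)}-1\big|^2|k|^{\beta'-4}\,dk=C|x-y|^{2-\beta'}.
\]
Gaussian chaining then gives $\E\sup_{|x|\leq L}|\Psi(x)|^4\leq CL^{4-2\beta'}$ for all $L>0$. By Lemma \ref{L:Stationary}, $\E|Y_t|^8\leq Ct^8$. We split according to the smallest $j\geq0$ with $|Y_t|\leq2^jt$ and use the Cauchy--Schwarz inequality. This yields
\[
\E\,\Psi(Y_t)^2\leq C\sum_{j\geq0}(2^jt)^{2-\beta'}2^{-4j}\leq Ct^{2-\beta'}=o(t).\qedhere
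\]
\end{proof}

For $d\geq3$ we expect \eqref{Eq:Residual} to hold beyond the threshold, but a bound on the cost that ignores the shape of the visited set cannot show this. To see why, let $d-1<\beta<d$, and let $h\in\cH$ equal $\eta$ on the sphere of radius $L\geq1$. Since $h$ is divergence free, its average over the enclosed ball is $\eta$. The average of $u_1$ over that ball has variance at most $CL^{-\beta}$. Hence $\|h\|^2\geq c|\eta|^2L^\beta$, whereas the sphere meets only $CL^{d-1}$ cells.

To go further one must show that trajectories rarely fill such surfaces. For $d-1<\beta<2d-4$ and $\varphi$ of compact support, Lemma \ref{L:Energy} with $R=1$ shows what would suffice. Property \eqref{Eq:Residual} would follow from the bound
\[
\E\sum_{z,z'\in\cA^\eta}(1+|z-z'|)^{\beta+2-2d}\leq Ct,
\]
uniformly in $t\geq1$, $\kappa\in(0,1]$ and $|\eta|\leq1$. We do not know how to prove this bound.

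\appendix

\section{Stationarity and the Nash bound}\label{S:Appendix}

\begin{proof}[Proof of Lemma \ref{L:Stationary}]
Fix a continuous path $W$. Let $T^\gamma(x)$ be the position at time $s$ of the solution started at $x$, with drift $u+\eta$. After subtracting $\sqrt{2\kappa}\,W$, the solution satisfies an ordinary differential equation whose field is divergence free and grows at most linearly. So $T^\gamma$ is a volume preserving diffeomorphism. Let $S^\gamma$ be its inverse. By uniqueness,
\[
T^\gamma(x)=x+T^{\tau_x\gamma}(0),\qquad S^\gamma(y)=y+S^{\tau_y\gamma}(0).
\]
Let $w$ be a probability density on $\R^d$. We use the invariance of $\nu$, the change of variables $y=T^\gamma(x)$, and the invariance of $\nu$ again:
\begin{align*}
\int f(\tau_{T^\gamma(0)}\gamma)\,d\nu
&=\iint f(\tau_{T^\gamma(x)}\gamma)\,w(x)\,dx\,d\nu
=\iint f(\tau_y\gamma)\,w\big(y+S^{\tau_y\gamma}(0)\big)\,dy\,d\nu\\
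&=\iint f(\gamma)\,w\big(y+S^\gamma(0)\big)\,dy\,d\nu=\int f\,d\nu.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Nash}]
Suppose first that $V$ has compact support. Solutions of $\partial_sf=\kappa\Delta f\pm V\cdot\nabla f$ satisfy
\[
\|f_s\|_1\leq\|f_0\|_1,\qquad \frac{d}{ds}\|f_s\|_2^2=-2\kappa\|\nabla f_s\|_2^2.
\]
Nash's inequality $\|f\|_2^{2+4/d}\leq C_d\|\nabla f\|_2^2\,\|f\|_1^{4/d}$ then gives $\|f_s\|_2\leq C_d(\kappa s)^{-d/4}\|f_0\|_1$ for both signs. The two semigroups are adjoint to each other. So each maps $L^1$ to $L^\infty$ with norm at most $C_d(\kappa s)^{-d/2}$, which is the claim.

In general, the Poincar\'e lemma gives a smooth skew matrix field $H$ with $V=\nabla\cdot H$. Multiplying $H$ by a cutoff, we obtain a compactly supported divergence-free field that equals $V$ on the ball of radius $L$. The two diffusions coincide until they leave this ball. Since there is no explosion, the bound passes to the limit $L\to\infty$.
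\end{proof}

\end{document}
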